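\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\co}{\mathcal O}
\newcommand{\tB}{\widetilde B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tr}{Tr}
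\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stability conditions from quantum cohomology]{Stability conditions from the quantum cohomology of toric Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum cohomology central charge of a smooth toric Fano variety $X$, of any dimension, lifts to a holomorphic map from the whole of $H^2(X,\C)$ to the space of Bridgeland stability conditions. Skyscraper sheaves are stable near the large radius limit. In the opposite limit the stability conditions decompose $D^b(\coh X)$ according to the eigenvalues of quantum multiplication by $c_1(X)$. This gives the paths predicted by the noncommutative minimal model program, from the geometric region to a full exceptional sequence. The lift comes from a more general theorem: for every convenient nondegenerate Laurent polynomial, the exponential periods are the central charge of a canonical stability condition on the Fukaya--Seidel category.
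\end{abstract}

\maketitle

\section{Introduction}

Bridgeland \cite{B1} defined stability conditions on a triangulated category $\cD$ in order to give a mathematical form to Douglas's $\Pi$-stability. They form a complex manifold $\Stab(\cD)$, on which the central charge is a local coordinate. In physics the central charge is prescribed: it is the vector $\Pi$ of periods of the mirror family. One therefore expects the period map to lift to $\Stab(\cD)$ over the whole moduli space, see \cite{B2}.

For a Fano variety $X$ the periods are solutions of the quantum differential equation, and Iritani \cite{Ir} singled out a \emph{quantum cohomology central charge} $Z_\tau$ for $\tau\in H^2(X,\C)$. The noncommutative minimal model program of Halpern-Leistner \cite{HL} predicts paths of stability conditions with such central charges. These should end in a semiorthogonal decomposition of $D^b(\coh X)$, and one wants them to start in the geometric region, where skyscraper sheaves are stable. The projective line is treated in \cite{HL}. Zuliani \cite{Zu} considered projective spaces, and Karube--Robotis--Zuliani \cite{KRZ} considered Grassmannians, quadrics and some cubics. These authors lift $Z_\tau$ at the far end of the path, and they reach the geometric region after changing the solution or deforming the equation. Li \cite{Li2} has shown that every smooth projective variety carries stability conditions, but his central charges have no quantum corrections.

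On the mirror side one has a function $F$ and a holomorphic volume form $\Omega$. The integrals $\int e^{-F}\Omega$ should define a stability condition on the Fukaya--Seidel category; compare the conjectures in \cite{Jo,HKKP}. In complex dimension one this is a theorem of Haiden--Katzarkov--Kontsevich \cite{HKK}, whose proof uses flat surfaces. The $A_2$ singularity was treated by Bridgeland--Qiu--Sutherland \cite{BQS}.

Exceptional sequences give another approach to $\Stab(\cD)$. Macr\`i \cite{Ma} constructed stability conditions from them, and Dimitrov--Katzarkov \cite{DK} studied which stability conditions arise in this way. Ruan--Wang \cite{RW} handled the weighted projective line of weight type $(2)$, the mirror of $x^2+x^{-1}$, in two steps. They first work with t-stabilities in the sense of \cite{GKR}, where there is no central charge, and then return to stability conditions. We also begin with t-stabilities attached to exceptional sequences. In higher dimension the semistable objects cannot be listed, and we use complex analysis in place of a classification.

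We prove two theorems. Let $F$ be a nondegenerate Laurent polynomial in any number of variables, whose Newton polytope contains the origin in its interior. Theorem \ref{thm:laurent} states that
\[
L\longmapsto\int_L e^{-F}\Omega
\]
is the central charge of a canonical stability condition on the Fukaya--Seidel category of $F$. This stability condition has the support property and depends holomorphically on $F$. Now let $X$ be a smooth toric Fano variety. Theorem \ref{thm:toric} states that $Z_\tau$ lifts to a holomorphic map
\[
H^2(X,\C)\longrightarrow\Stab(D^b(\coh X)),\qquad \tau\longmapsto\sigma_\tau,
\]
which is equivariant for the Picard group. For every $\tau$, the path $\sigma_{\tau+(\log r)c_1(X)}$ is geometric for small $r>0$. As $r\to\infty$, it produces a semiorthogonal decomposition indexed by the imaginary parts of the eigenvalues of quantum multiplication by $c_1(X)$. We do not address the representation of stable objects by special Lagrangians.

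If the critical values of $F$ are far apart, then the Lefschetz thimbles give a t-stability which is almost compatible with the periods, and it can be corrected to a stability condition. The difficulty is to continue this to all $F$, since a stable object might become massless. After a finite covering of the torus, we place an arbitrary $F$ at the centre of a holomorphic disc along whose boundary the thimble construction applies. A maximum principle then excludes massless objects inside the disc. A Schwarz lemma for the quantum differential equation controls the large radius limit.

Section 2 collects the results that we quote on stability conditions, Fukaya--Seidel categories and mirror symmetry. In Section 3 we glue t-stabilities and prove the maximum principle. Section 4 contains the construction for Laurent polynomials, and Section 5 treats toric Fano varieties.

All triangulated categories are $\C$-linear, Ext-finite and dg enhanced, and have a full exceptional sequence. We write $\langle\mathcal S\rangle$ for the extension closure of a set of objects, and $\Tr(\mathcal S)$ for the triangulated subcategory that it generates. In an exceptional sequence or a semiorthogonal decomposition there are no morphisms from a later term to an earlier one. The letter $C$ denotes constants which may change from line to line.

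\section{Preliminaries}

\subsection{Stability conditions}

A \emph{slicing} $\cP$ of $\cD$ is a t-stability indexed by $\R$ with $\cP(\phi+1)=\cP(\phi)[1]$. The largest and smallest phases in the Harder--Narasimhan (HN) filtration of $E\ne0$ are denoted by $\phi^\pm(E)$. Put $d(\cP,\cQ)=\sup_{E,\pm}|\phi_\cP^\pm(E)-\phi_\cQ^\pm(E)|$. By \cite[Lem.~6.1]{B1}, $d(\cP,\cQ)\le\eps$ as soon as $\cP(\phi)\subset\cQ[\phi-\eps,\phi+\eps]$ for all $\phi$.

A \emph{stability condition} $\sigma=(Z,\cP_\sigma)$ consists of a slicing and a homomorphism $Z\colon K_0(\cD)\to\C$ which sends the nonzero objects of $\cP_\sigma(\phi)$ to $\R_{>0}e^{i\pi\phi}$. The mass $m_\sigma(E)$ is the sum of $|Z|$ over the HN factors of $E$. For $W\in\Hom(K_0(\cD),\C)$ put
\[
\|W\|_\sigma=\sup_{E\text{ semistable}}\frac{|W(E)|}{|Z(E)|}=\sup_{E\neq0}\frac{|W(E)|}{m_\sigma(E)}.
\]
We always require the \emph{support property}, that is, $\|W\|_\sigma<\infty$ for all $W$. Semistable objects of bounded mass then have finitely many classes. The topology of $\Stab(\cD)$ is given by the generalized metric
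\[
\dist(\sigma,\sigma')=\max\Big\{d(\cP_\sigma,\cP_{\sigma'}),\ \sup_{E\ne0}|\log m_\sigma(E)-\log m_{\sigma'}(E)|\Big\}.
\]
A \emph{lift} of a family of central charges is a continuous family of stability conditions with these central charges.

\begin{prop}\label{prop:basic}
\begin{itemize}
\item[(i)] The map $\sigma\mapsto Z$ is a local homeomorphism. Two stability conditions with the same central charge coincide if their slicings have distance less than $1$.
\item[(ii)] There are absolute constants $\eps_0,C>0$ such that the ball $\|W-Z\|_\sigma<\eps_0$ has a lift $\sigma_W$ through $\sigma$, and $\dist(\sigma,\sigma_W)\le C\|W-Z\|_\sigma$.
\item[(iii)] Stability of a given object is an open condition.
\end{itemize}
\end{prop}

See \cite[Sections 6--8]{B1} for (i) and (ii), where the estimate for masses uses their triangle inequality \cite[Prop.~3.3]{Ik}, and \cite[Prop.~3.3]{BM} for (iii). By (i), a family of stability conditions is continuous if its central charges are continuous and its slicings stay within $1/4$ of a continuous family of slicings.

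\begin{lem}\label{lem:path}
Let $Z_s$, $0\le s\le a$, be a smooth path with a lift $\sigma_s$ on $[0,a)$. If $\|\partial_sZ_s\|_{\sigma_s}\le M$, then $\dist(\sigma_s,\sigma_{s'})\le CM|s-s'|$ and the lift extends to $[0,a]$.
\end{lem}

\begin{proof}
The estimate follows by integrating Proposition \ref{prop:basic}(ii). It shows that the norms $\|\cdot\|_{\sigma_s}$ are uniformly equivalent. Hence (ii), applied at $\sigma_s$ with $s$ close to $a$, extends the lift.
\end{proof}

\subsection{Laurent polynomials and thimbles}\label{sec:thimbles}

Let $T=(\C^*)^N$ and $\Omega=(2\pi i)^{-N}\bigwedge_i dx_i/x_i$. Let $\Delta\subset\R^N$ be a lattice polytope with $0$ in its interior, and let $V$ be the space of Laurent polynomials supported in $\Delta$. Write $F_\delta$ for the part of $F\in V$ supported on a face $\delta$. We call $F$ \emph{nondegenerate} if $F_\delta$ has no critical point in $T$ for every proper face $\delta$. These $F$ form a Zariski open set $B\subset V$, which is stable under scaling and under adding interior monomials. Let $\tB$ be its universal cover.

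By Kouchnirenko \cite{Ko}, each $F\in B$ has $n=\Vol(\Delta)$ critical points with multiplicity, where $\Vol$ is $N!$ times the volume. We call $F$ \emph{Morse} if they are all nondegenerate; critical values are allowed to coincide. Morse functions are dense by Sard's theorem. The groups $H_N(T,\Re F\gg0)$ form a local system of rank $n$ on $B$, and
\[
Z_F(L)=\int_Le^{-F}\Omega
\]
is holomorphic on $\tB$, see \cite[Section 3]{Ir}.

Nondegeneracy implies that the fibres of $F$ over a bounded set are transverse to the large level sets of $\sum_i(\log|x_i|)^2$, locally uniformly in $F$. The \emph{Fukaya--Seidel category} of $F$ is the derived partially wrapped Fukaya category of $T$, graded by $\Omega$ and stopped at a fibre over a large positive number. A nondegenerate critical point and a path from its value to $+\infty$ determine a Lefschetz thimble. We use only the following standard properties, for which we refer to \cite[Part III]{Se} and \cite{GPS1}.

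\begin{itemize}
\item[(T1)] The categories form a local system on $B$. Thus there is a single category $\cD$ over $\tB$, on which deck transformations act by autoequivalences. A graded thimble is an object of $\cD$ which is unchanged by deformations of $F$ and of the path. Raising its grading by $1$ is the shift $[1]$. Homology classes of thimbles identify $K_0(\cD)$ with $H_N(T,\Re F\gg0)$.
\item[(T2)] For Morse $F$, a distinguished system of paths gives a full exceptional sequence. The morphisms from an earlier thimble to a later one are the Floer cohomology of their vanishing cycles. Thimbles along parallel rays $u+\R_{\ge0}e^{i\theta}$, $|\theta|<\pi/2$, are ordered by decreasing $\Im(e^{-i\theta}u)$.
\item[(T3)] Suppose that the path of $L$ is moved across the critical value of an adjacent thimble $L'$, the grading being continuous at the critical point of $L$. Then $L$ is replaced by its mutation through $L'$. Each of the old and new objects lies in the extension closure of the other and the shifts of $L'$. They are isomorphic if $L$ and $L'$ are orthogonal.
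\item[(T4)] Let $p\colon T\to T$ be a finite covering with group $\Gamma$. There are exact functors $p^*,p_*$ between the categories of $F$ and $F\circ p$, compatible with deformation and adjoint on both sides. The first sends a graded thimble to the sum of its lifts, the second sends a graded thimble to its image, and $p^*p_*\cong\bigoplus_{\gamma\in\Gamma}\gamma$.
\end{itemize}
Property (T4) expresses the fact that thimbles and holomorphic discs lift to the covering. The directed category of $F\circ p$ is therefore a Galois covering of that of $F$, and $p^*,p_*$ are its pull-up and push-down functors.

A \emph{block} is a finite product of copies of $D^b(A_1)$ and $D^b(A_2)$, the derived categories of the corresponding quivers. Blocks arise as follows. Suppose that $F$ is close to a function $g$ near some critical points of $g$ of type $A_1$ or $A_2$ with a common value $u$, and that $F$ has no other critical values near $u$. Take paths from these critical values which leave a small disc around $u$ along one ray. Vanishing cycles from different critical points of $g$ lie in disjoint Milnor balls, and the two cycles of an $A_2$ point meet once. By (T2) and (T3), the thimbles generate a block, which does not change as $F$ varies.

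Let $L$ be a graded thimble along a ray from the critical value $u$ in the direction $\theta$. Stationary phase gives
\[
Z_{rF}(L)=c\,r^{-N/2}e^{-ru}(1+O(r^{-1})),\qquad r\to+\infty,
\]
with $c\ne0$. At the critical point the grading has the value $\alpha+N\theta/2\pi$, where $c=|c|e^{i\pi\alpha}$. Hence a grading is the same as a choice of $\log c$. We put
\[
\ell_F(L)=\log c-u,\qquad \phi_F(L)=\Im\ell_F(L)/\pi .
\]
Note that $\ell_{rF}(L)=\log c-\frac N2\log r-ru$.

\subsection{Toric Fano varieties}\label{sec:toric}

Let $X$ be a smooth toric Fano variety of dimension $N$, with ray generators $b_i$ and toric divisors $D_i$. We use complex degrees on $H^*(X)=H^*(X,\C)$. This ring is generated by $H^2(X)$. For $\tau\in H^2(X)$ the small quantum product is a finite sum
\begin{equation}\label{eq:product}
a*_\tau a'=a\cup a'+\sum_{\beta\ne0}e^{\tau\cdot\beta}(a*a')_\beta
\end{equation}
over effective classes $\beta$. Here $(a*a')_\beta$ has degree $\deg a+\deg a'-c_1\cdot\beta$, and $c_1\cdot\beta\ge1$.

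The connection $\partial_D+D*_\tau$, $D\in H^2(X)$, has a fundamental solution $S(\tau)e^{-\tau}$, where $S$ is a convergent power series in the $e^{\tau\cdot\beta}$ with constant term $1$. Let $\widehat\Gamma_X$ be the Gamma class, and let $\Ch=\sum_k(2\pi i)^k\mathrm{ch}_k$. For $a\in H^*(X)$ put
\[
Z^a_\tau(E)=(2\pi i)^{-N}\int_Xa\cup S(\tau)\big(e^{-\tau}\,\widehat\Gamma_X\Ch(E)\big).
\]
Iritani's central charge is $Z_\tau=Z^1_\tau$, and we have
\begin{equation}\label{eq:qde}
\partial_DZ_\tau^a=-Z_\tau^{D*_\tau a}.
\end{equation}

Let $\Delta=\conv(b_i)$ and $F_t=\sum_ie^{t_i}x^{b_i}$. Every $F_t$ is nondegenerate, because the vertices of a facet are linearly independent.

\begin{thm}[Mirror symmetry]\label{thm:mirror}
There is an equivalence $\cD\cong D^b(\coh X)$ under which $Z_{F_t}=Z_\tau$ for $\tau=\sum_it_iD_i$. The critical values of $F_t$ are the eigenvalues of $c_1*_\tau$, with multiplicities.
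\end{thm}

The equivalence combines \cite{Ku,Zh,GPS2}. The comparison of quantum cohomology with $F_t$ and its periods is due to Givental and Iritani \cite[Section 4]{Ir}. Its compatibility with the equivalence is proved by Fang \cite{Fa} and Fang--Zhou \cite{FZ}. The identity $Z_{F_t}=Z_\tau$ extends to all $t$ by analytic continuation.

\section{Gluing and extension}

\subsection{Glued t-stabilities}

Let $(\cA_1,\dots,\cA_l)$ be a semiorthogonal decomposition of $\cD$ into blocks, and let $n$ be the rank of $K_0(\cD)$. The components of an object $Y$ are denoted by $Y_j\in\cA_j$. Fix representatives for the indecomposable objects of each block up to shift. There are at most $2n$ of them altogether.

\begin{lem}\label{lem:slicing}
Given slicings $\cP_j$ of $\cA_j$, there is a unique slicing $\cP$ of $\cD$ with
\[
\cP(\le\phi)=\langle\cP_1(\le\phi),\dots,\cP_l(\le\phi)\rangle=\{Y\mid Y_j\in\cP_j(\le\phi)\text{ for all }j\}.
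\]
It has at most $2n$ phases modulo $\Z$. If each $\cP_j$ is moved by at most $\eps$, then so is $\cP$.
\end{lem}

\begin{proof}
The blocks are admissible. Gluing of t-structures \cite[Thm.~1.4.10]{BBD}, with $\cA_l$ as the closed part, shows by induction that $\cP(\le\phi)$ is the coaisle of a bounded t-structure. These coaisles increase with $\phi$. They are constant on each interval $[\phi',\phi'')$ between consecutive phases of the $\cP_j$. Successive truncation therefore gives finite HN filtrations. The last assertion follows from the inclusions between coaisles and between their orthogonals.
\end{proof}

We call $\cP$ the \emph{glued slicing}. The usual gluing of stability conditions \cite{CP,HJR} requires the later blocks to have larger phases. In the next result they may have much smaller masses instead.

\begin{prop}\label{prop:glue}
Fix $\theta\in(0,\pi/2)$ and $\eps>0$. There is a constant $M$ with the following property. Let $(Z_j,\cP_j)\in\Stab(\cA_j)$, $w_j\in\C$ and $R_j\ge1$. Assume that the representatives $E$ in $\cA_j$ satisfy
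\[
|\log m(E)-\Re w_j|\le R_j,\qquad|\pi\phi^\pm(E)-\Im w_j|\le R_j,
\]
and that
\[
\Im\big(e^{-i\theta}(w_j-w_i)\big)\ge M(R_i+R_j)\qquad\text{for }i<j.
\]
Then there is a stability condition $\sigma$ with central charge $Z=\bigoplus_jZ_j$ whose slicing is within $\eps$ of the glued slicing $\cP$.
\end{prop}

\begin{proof}
We may assume $\eps<1/8n$. Let $0\ne Y\in\cP(\phi)$. Write $Y_j=Y_j'\oplus Y_j''$, where $Y_j'\in\cP_j(\phi)$ and every indecomposable summand of $Y''_j$ has $\phi^-<\phi$. We first show that the $Y_j''$ contribute little to $Z(Y)$.

Put $c=1+\cot\theta$ and $h_j=\cot\theta\,\Im w_j-\Re w_j=\Im(e^{-i\theta}w_j)/\sin\theta$. For a representative $E$ put $\mu(E[k])=e^{\pi(\phi-k)\cot\theta}$, and extend $\mu$ additively to direct sums. If $E[k]$ is a summand of $Y_j$, then $\pi(\phi-k)\ge\Im w_j-R_j$. If it is a summand of $Y_j'$, then also $\pi(\phi-k)\le\Im w_j+R_j$. Hence
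\[
G_j:=m(Y_j')\ge\mu(Y_j')e^{-h_j-cR_j},\qquad H_j:=\mu(Y_j'')e^{-h_j+cR_j}\ge m(Y_j'').
\]

Let $A$ run through the indecomposable semistable objects of $\cA_j$ of phase less than $\phi$. We have $\Hom(Y,A)=0$, and $\Hom^\bullet(Y_i,A)=0$ for $i>j$. The filtration of $Y$ by its components thus gives
\[
\dim\Hom(Y_j,A)\le\sum_{i<j}\dim\Hom(Y_i,A[1]).
\]
Each summand $E[k]$ of $Y_j''$ has a nonzero map to some $A=E'[k']$ of phase $\phi^-(E[k])$, and then $\pi|k-k'|\le2R_j$. It follows that
\[
\mu(Y_j'')\le e^{2cR_j}\sum_A\mu(A)\dim\Hom(Y_j,A)\le C_0e^{2cR_j}\sum_{i<j}\mu(Y_i).
\]
The constant $C_0$ depends only on $\theta$ and on the graded morphism spaces between the representatives. Therefore
\[
H_j\le C_0\sum_{i<j}e^{h_i-h_j+cR_i+3cR_j}(G_i+H_i).
\]
The coefficients are as small as we wish when $M$ is large. Summing over $j$, we can arrange that $\sum H_j\le\sin(\pi\eps)\sum G_j$. In particular some $Y_j'$ is nonzero. Since $|Z(Y)-e^{i\pi\phi}\sum G_j|\le\sum H_j$, the phase of $Z(Y)$ is within $\eps$ of $\phi$, and $|Z(Y)|$ has a positive lower bound independent of $Y$.

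Choose $\phi_0$ at distance at least $1/4n$ from all phases of $\cP$. Then $\Im(e^{-i\pi\phi_0}Z)$ has a positive lower bound on the nonzero objects of the heart $\cP(\phi_0,\phi_0+1]$. So this heart has finite length and $n$ simple objects. Together with $Z$ it defines a stability condition $\sigma$ with the support property. If $Y\in\cP(\phi)$ lies in the heart, then its subobjects lie in $\cP(\phi_0,\phi]$ and its quotients in $\cP[\phi,\phi_0+1]$. Hence $Y\in\cP_\sigma[\phi-\eps,\phi+\eps]$.
\end{proof}

\subsection{The maximum principle}

Let $\mathbb D\subset\C$ be a closed disc.

\begin{lem}\label{lem:max}
Let $Z_\zeta$ and $W_\zeta$ be holomorphic maps from $\mathbb D$ to $\Hom(K_0(\cD),\C)$, and let $\sigma_\zeta$ be a lift of $Z_\zeta$. Then $\|W_\zeta\|_{\sigma_\zeta}$ attains its maximum on $\partial\mathbb D$.
\end{lem}

\begin{proof}
For $\eta>0$ consider the continuous function
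\[
f_\eta(\zeta)=\sup_{E\ne0}\frac{|W_\zeta(E)|}{m_{\sigma_\zeta}(E)^{1+\eta}}.
\]
Fix $\zeta_0$. Passing to the stable factors of $E$ shows that the supremum may be taken over stable objects. By the support property the quotient tends to $0$ as the class of a stable object tends to infinity. So the supremum at $\zeta_0$ is attained by a stable object $E$. This object remains stable near $\zeta_0$. Hence $f_\eta\ge|W_\zeta(E)|/|Z_\zeta(E)|^{1+\eta}$ near $\zeta_0$, with equality at $\zeta_0$. The right side is locally the modulus of a holomorphic function. Thus $f_\eta$ satisfies the local submean inequality and is subharmonic.

Let $c>0$ be a lower bound for all masses over $\partial\mathbb D$. For any $E\neq0$ and $\zeta\in\mathbb D$ we obtain
\[
\frac{|W_\zeta(E)|}{m_{\sigma_\zeta}(E)^{1+\eta}}\le\max_{\partial\mathbb D}f_\eta\le c^{-\eta}\max_{\partial\mathbb D}\|W\|_\sigma .
\]
Now let $\eta\to0$.
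\end{proof}

This gives an analogue of the continuity principle of Hartogs.

\begin{prop}\label{prop:hartogs}
Let $U$ be a convex subset of a finite-dimensional real vector space, and let $s_0\in U$. Let $Z_{s,\zeta}$ be smooth on $U\times\mathbb D$ and holomorphic in $\zeta$. Then every lift over $(U\times\partial\mathbb D)\cup(\{s_0\}\times\mathbb D)$ extends to $U\times\mathbb D$.
\end{prop}

\begin{proof}
First let $U=[0,1]$ and $s_0=0$. A lift over $[0,a]\times\mathbb D$ extends slightly beyond $a$, by compactness. It agrees with the given boundary lift by uniqueness of path lifting. Suppose that there is a lift over $[0,a)\times\mathbb D$. The norm of $\partial_sZ$ is bounded on the compact set $[0,1]\times\partial\mathbb D$. By Lemma \ref{lem:max} the same bound holds on $[0,a)\times\mathbb D$, and by Lemma \ref{lem:path} each path with fixed $\zeta$ lifts up to $s=a$. For a local homeomorphism of Hausdorff spaces, the lifts of a continuous family of paths form a continuous family if their initial points do. So the lift extends to $[0,a]\times\mathbb D$, and hence to $[0,1]\times\mathbb D$.

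For general $U$, apply this to the segments issuing from $s_0$ and use the same continuity statement.
\end{proof}

\section{Stability conditions for Laurent polynomials}

In this section we use the notation of Subsection \ref{sec:thimbles}. We lift $Z_{rF}$ for large $r$ when $F$ has mild critical points, and then continue the lift to $r=1$.

\subsection{Canonical lifts}

Let $F\in\tB$ be Morse. Call $\theta\in(0,\pi/2)$ \emph{admissible} if no nonzero difference of critical values lies in $\R e^{i\theta}$. By Lemma \ref{lem:slicing} there is a slicing $\cQ_{F,\theta}$, the \emph{thimble slicing}, with
\[
\cQ_{F,\theta}(\le\phi)=\langle L\mid L\text{ is a graded thimble in the direction }\theta,\ \phi_F(L)\le\phi\rangle .
\]

\begin{lem}\label{lem:theta}
If $\theta$ and $\theta'$ are admissible, then $\cQ_{rF,\theta}=\cQ_{rF,\theta'}$ for all large $r$.
\end{lem}

\begin{proof}
It is enough to cross one direction $\theta_0$ which is not admissible. By (T3), a new thimble with critical value $u$ lies in the extension closure of the old one, which has the same phase, and of finitely many shifts of old thimbles with values $u'\in u+\R_{>0}e^{i\theta_0}$. Since $\Im u'>\Im u$, the latter have smaller phases for large $r$. This gives one inclusion of coaisles. The other is symmetric.
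\end{proof}

\begin{defn}
Let $F$ be Morse. A lift $\sigma_r$ of $Z_{rF}$, $r\ge r_0$, is canonical if $d(\cP_{\sigma_r},\cQ_{rF,\theta})\le1/4$ for all large $r$. For a family $U$ in $\tB$, a lift of $Z_{rF}$ over $U\times[r_0,\infty)$ is canonical if it is so for every Morse $F\in U$.
\end{defn}

Canonical lifts are unique whenever the Morse functions are dense in $U$, by Proposition \ref{prop:basic}(i) and uniqueness of path lifting. In particular, canonical lifts over open subsets of $\tB$ agree on overlaps.

\subsection{Critical points of type $A_2$}

Number the indecomposable objects $Y_j$, $j\in\Z$, of $D^b(A_2)$ so that there are triangles $Y_j\to Y_{j+1}\to Y_{j+2}\to Y_{j+3}=Y_j[1]$. The functions
\[
z_j(s)=2\pi i\,e^{\pi ij/3}\Ai(e^{-2\pi ij/3}s)
\]
are the exponential periods of $x^3/3-sx$. They satisfy $z_{j+1}=z_j+z_{j+2}$, so they define a central charge $Z^{\Ai}_s(Y_j)=z_j(s)$. Let $\Sigma_j$ be the sector $2\pi j/3\le\arg s\le2\pi(j+1)/3$. In its interior, the horizontal thimbles have the periods $z_j$ and $z_{j+1}$.

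The zeros of $\Ai$ are negative real numbers. Hence $\psi_j=\frac1\pi\arg z_j$ has a continuous branch on $\Sigma_{j-1}\cup\Sigma_j$ with $\psi_j(0)=\frac12+\frac j3$. The existence statement in the next lemma is known \cite{BQS,HKK}. We give a proof because we need the estimate.

\begin{lem}\label{lem:airy}
There is a lift $\sigma_s^{\Ai}$ of $Z_s^{\Ai}$ over $\C$ such that $Y_j,Y_{j+1}$ are stable of phases $\psi_j,\psi_{j+1}$ on $\Sigma_j$. It satisfies
\[
\|\partial_sZ^{\Ai}_s\|_{\sigma^{\Ai}_s}\le C(1+|s|)^{1/2},\qquad\dist(\sigma_s^{\Ai},\sigma_0^{\Ai})\le C(1+|s|)^{3/2}.
\]
\end{lem}

\begin{proof}
For $s\ge0$ we have $z_{\pm1}/z_0=\frac12(1\pm i\Bi(s)/\Ai(s))$ and $\Bi(s)/\Ai(s)\ge\sqrt3$. By symmetry, $\psi_{j+1}-\psi_j\in[\frac13,\frac12)$ on both boundary rays of $\Sigma_j$. At infinity in $\Sigma_0$, the asymptotics of $\Ai$ give $\psi_1-\psi_0=\frac12+\frac4{3\pi}\Im s^{3/2}+o(1)$. The minimum principle for harmonic functions yields $\psi_{j+1}-\psi_j\ge\frac13$ on $\Sigma_j$.

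For $s\in\Sigma_j$ choose an integer $k\ge1$ with $|\psi_j+k-\psi_{j+1}|<1$. The heart $\langle Y_j[k],Y_{j+1}\rangle$ gives a stability condition with the required phases. The object $Y_{j+2}$ is semistable exactly when $\psi_{j+1}-\psi_j\le1$. On a boundary ray all indecomposable objects are stable, and the two definitions agree.

On $\Sigma_j$ the logarithmic derivatives of $z_j$ and $z_{j+1}$ are $O((1+|s|)^{1/2})$. When $Y_{j+2}$ is semistable, the angle between $z_{j+1}$ and $-z_j$ is at most $2\pi/3$, so $|z_{j+2}|\ge\frac12(|z_j|+|z_{j+1}|)$. This proves the first estimate. The second follows from Lemma \ref{lem:path}.
\end{proof}

\begin{prop}\label{prop:mild}
Suppose that all critical points of $F_0\in\tB$ have type $A_1$ or $A_2$. Then there is a canonical lift over $U\times[r_0,\infty)$, for some neighbourhood $U$ of $F_0$ and some $r_0$. If $F_0$ is Morse, then the distance from its slicing at $rF_0$ to $\cQ_{rF_0,\theta}$ tends to $0$.
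\end{prop}

\begin{proof}
Let $u_1,\dots,u_l$ be the distinct critical values of $F_0$. Choose $\theta\in(0,\pi/2)$ and the numbering so that $\Im(e^{-i\theta}u_j)$ is strictly decreasing. The rays from the $u_j$ give a decomposition into blocks $\cA_j$, valid for all $F$ near $F_0$. We construct stability conditions on the factors of these blocks.

On a factor of type $A_1$, generated by $L$, we have $Z_{rF}(L)=\exp(\ell_{rF}(L)+o(1))$ uniformly in $F$. This choice of logarithm defines the stability condition.

Near a point of type $A_2$ there are coordinates $(x,y)$, holomorphic in $F$, with
\[
F=c+x^3/3-sx+y_1^2+\dots+y_{N-1}^2,\qquad\Omega=f(x,y)\,dx\wedge dy.
\]
Here $c,s,f$ depend holomorphically on $F$, and $f$ does not vanish. The function $s$ is a submersion at $F_0$, since the differentials of the elements of $V$ span every cotangent space of $T$. Fix a branch of $\log f$. This identifies the gradings of thimbles with those in the Airy model.

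Let $L_j$ be the thimble corresponding to $z_j$ over the interior of $\Sigma_{j-1}\cup\Sigma_j$, with the grading given by the asymptotics of $\psi_j$. Then $L_{j+3}=L_j[1]$. On the ray $\Sigma_{j-1}\cap\Sigma_j$ the difference $\psi_{j+1}-(\psi_{j-1}+1)$ tends to $0$ at infinity. So $L_{j+1}$ and $L_{j+2}$ have the same grading there, and by (T3) they are isomorphic modulo $\Tr(L_j)$. Write $L_j=Y_{k_j}$. Two of the $Y_k$ which are not shifts of each other are isomorphic modulo the third indecomposable only if their indices are adjacent. Thus $|k_{j+1}-k_j|=1$ and $k_{j+3}=k_j+3$. After renumbering, $L_j=Y_j$ for all $j$.

We next derive the uniform approximation of Chester--Friedman--Ursell \cite{CFU}. The Wronskian of $z_0,z_1$ does not vanish. Hence there are unique functions $a,b$ of $(F,r)$, holomorphic in $F$, such that on this factor
\begin{equation}\label{eq:cfu}
Z_{rF}=e^{-rc}(\pi/r)^{(N-1)/2}r^{-1/3}\big(a\,Z^{\Ai}+b\,r^{-1/3}\partial Z^{\Ai}\big)\big|_{r^{2/3}s}.
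\end{equation}
On a small circle $|s|=\text{const}$, stationary phase at the two critical points shows that $(a,b)$ converges uniformly as $r\to\infty$. The limit is the solution of $a_0\pm b_0\sqrt s=f(\pm\sqrt s,0)$. Since $a_0,b_0$ are holomorphic in $s$, the convergence is uniform inside the circle as well. Thus $b$ is bounded and $a$ is close to $f(0,0)$, if $U$ is small and $r$ is large.

By Lemma \ref{lem:airy}, the norm of $(b/a)r^{-1/3}\partial Z^{\Ai}$ at $\sigma^{\Ai}_{r^{2/3}s}$ is at most $C(r^{-1/3}+|s|^{1/2})$. We deform $\sigma^{\Ai}_{r^{2/3}s}$ by this small term, using Proposition \ref{prop:basic}(ii). We then multiply by the remaining scalar in \eqref{eq:cfu}, shifting phases by $(\Im\log a-r\Im c)/\pi$ with $\log a$ close to $\log f(0,0)$. This defines the stability condition on the factor.

Let $\eta>0$. If $U$ is small and $r$ is large, the resulting stability conditions on $\cA_j$ satisfy the first hypothesis of Proposition \ref{prop:glue} with $w_j=-ru_j$ and $R_j=\eta r$. For factors of type $A_2$ this uses the second estimate of Lemma \ref{lem:airy}. For small $\eta$ the second hypothesis holds too. With $\eps=1/8$ we obtain a lift over $U\times[r_0,\infty)$. It is continuous because the glued slicings are.

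It remains to see that it is canonical. Let $F\in U$ be Morse, and let $\theta'$ be admissible and close to $\theta$. The slicing $\cQ_{rF,\theta'}$ is glued from the thimble slicings of the blocks. So it suffices to compare slicings on each factor, up to an error of $1/8$. On a factor of type $A_1$ the error tends to $0$. This proves the proposition for Morse $F_0$, the last assertion holding because $\eps$ may be arbitrarily small. By uniqueness it also gives the following statement.
\begin{itemize}
\item[$(*)$] A lift over $U\times[r_0,\infty)$, with $U\subset\tB$ open, is canonical if it is so for a dense set of Morse functions.
\end{itemize}
For a factor of type $A_2$ we may therefore assume that $s$ is in the interior of a sector $\Sigma_j$. For large $r$, the only indecomposable semistable objects are then the shifts of $L_j$ and $L_{j+1}$. Their phases differ from $\phi_{rF}(L_j)$ and $\phi_{rF}(L_{j+1})$ by less than $1/8$, if $U$ is small. The proof of Lemma \ref{lem:theta}, applied inside the factor, identifies the slicing of these horizontal thimbles with that for the direction $\theta'$.
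\end{proof}

\subsection{Discs with Morse boundary}

For a facet $\delta$ of $\Delta$, let $\nu_\delta\in\mathbb Q^N$ be the linear form which equals $1$ on $\delta$. Call $F_0\in B$ \emph{prepared} if the following conditions hold.
\begin{itemize}
\item[(a)] $V$ contains all polynomials of degree at most $2$ in $x_1,\dots,x_N$.
\item[(b)] There is an interior lattice point $v$ of $\Delta$ for which the numbers $\nu_\delta(v)$ are pairwise distinct. Moreover, for every facet $\delta$ and every $\xi\in\C^*$, the function $g_{\delta,\xi}=F_{0,\delta}+\xi x^v$ has $\Vol(\conv(v,\delta))$ nondegenerate critical points with nonzero values.
\end{itemize}

\begin{lem}\label{lem:cover}
For every $F_0\in B$ there is $k\ge1$ such that $F_0(x_1^k,\dots,x_N^k)$ is prepared with respect to $k\Delta$.
\end{lem}

\begin{proof}
Write $\nabla=(x_1\partial_1,\dots,x_N\partial_N)$. By nondegeneracy, $\nabla F_{0,\delta}$ extends to a finite map from the affine toric variety of the cone over $\delta$ to $\C^N$. Its degree is $n_\delta=\Vol(\conv(0,\delta))$, see \cite{Ko}. So for a general rational point $v$ in the interior of $\Delta$, the fibre over $-v$ consists of $n_\delta$ reduced points of $T$, and the $\nu_\delta(v)$ are distinct. These properties persist when $(F_0,\Delta,v)$ is replaced by $(F_0(x^k),k\Delta,kv)$. For suitable $k$ we may thus assume that $v$ is integral and that (a) holds.

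Consider the curve $Y=\{(x,c)\in T\times\C^*\mid\nabla F_{0,\delta}(x)=-cv\}$. The group $\C$ acts on it by $(x,c)\mapsto(e^{s\nu_\delta}x,e^sc)$. Hence $Y$ is smooth, and $c\colon Y\to\C^*$ is an unramified covering of degree $n_\delta$. On $Y$ we have $d\log(cx^{-v})=(1-\nu_\delta(v))\,d\log c$. So $cx^{-v}\colon Y\to\C^*$ is an unramified covering of degree
\[
(1-\nu_\delta(v))\,n_\delta=\Vol(\conv(v,\delta)).
\]
Its fibre over $\xi$ is the critical scheme of $g_{\delta,\xi}$. Euler's relation gives $F_{0,\delta}=-c\,\nu_\delta(v)$ on $Y$, so the critical values are $c(1-\nu_\delta(v))\ne0$.
\end{proof}

The point of the next proposition is that it holds for all $r\ge1$.

\begin{prop}\label{prop:boundary}
Let $F_0$ be prepared. There are a neighbourhood $U$ of $F_0$ and a number $R$ such that $F+\zeta x^v$ is Morse for $F\in U$ and $|\zeta|\ge R$. This family has a canonical lift defined for all $r\ge1$.
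\end{prop}

\begin{proof}
By compactness and uniqueness, it suffices to work in a small convex region where $F$ is near $F_0$, $|\zeta|^{-1}$ is near $0$, and $\arg\zeta$ is near $\arg\xi$ for a given $\xi$ of modulus $1$. Put $\rho_\delta=|\zeta|^{1/(1-\nu_\delta(v))}$. These are distinct positive powers of $|\zeta|$. As the region shrinks,
\begin{equation}\label{eq:rescale}
\rho_\delta^{-1}(F+\zeta x^v)(\rho_\delta^{\nu_\delta}y)\longrightarrow g_{\delta,\xi}(y)
\end{equation}
uniformly on compact subsets of $T$. Thus each critical point of $g_{\delta,\xi}$, with value $\gamma\ne0$, gives a nondegenerate critical point of $F+\zeta x^v$ with value $\rho_\delta(\gamma+o(1))$. The pyramids $\conv(v,\delta)$ subdivide $\Delta$. So we have found all $n$ critical points.

Group the critical points according to the pair $(\delta,\gamma)$, and write $\rho_j,\gamma_j$ for the data of the $j$th group. Choose $\theta\in(0,\pi/2)$ such that no $\gamma_j$, and no nonzero difference $\gamma_i-\gamma_j$, lies in $\R e^{i\theta}$. Put $w_j=-r\rho_j\gamma_j$. After ordering the groups we have
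\begin{equation}\label{eq:separation}
\Im\big(e^{-i\theta}(w_j-w_i)\big)\ge c_0r(\rho_i+\rho_j)\qquad(i<j)
\end{equation}
for some $c_0>0$ and all large $|\zeta|$.

The rescaling in \eqref{eq:rescale} is reached by a path in $B$ along which all critical values are multiplied by a common positive number. By (T1) it does not change the thimbles as objects. After rescaling, the vanishing cycles of one group lie in disjoint Morse charts of $g_{\delta,\xi}$. So the thimbles of each group in the direction $\theta$ are mutually orthogonal, and they generate a block which is constant on the region.

Let $L$ be a graded thimble of the $j$th group, with critical value $u$. We claim that
\begin{equation}\label{eq:uniform}
Z_{r(F+\zeta x^v)}(L)=\exp\big(\ell_{r(F+\zeta x^v)}(L)+o(1)\big)
\end{equation}
as $r\rho_j\to\infty$, uniformly on the region and for $r\ge1$. Cut the ray from $u$ at distance $\eps\rho_j$, for a small fixed $\eps$. The form $\Omega$ is invariant under rescaling. On the first part, stationary phase in the chart \eqref{eq:rescale}, with large parameter $r\rho_j$, gives the right side of \eqref{eq:uniform}.

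The second part is $\int e^{-r\lambda}I(\lambda)\,d\lambda$, where $I(\lambda)$ is the period of $\Omega/d(F+\zeta x^v)$ over the vanishing cycle. On this part $\lambda$ stays at distance at least $1$ from all critical values, by \eqref{eq:separation}. Also, nondegeneracy does not involve $\zeta$. The points $(F,\zeta,\lambda)$ in question form a semialgebraic set, and they approach the boundary of the base of this family of smooth fibres only when $|\zeta|+|\lambda|\to\infty$. Periods of algebraic families have moderate growth, by the regularity of the Gauss--Manin connection \cite[II.7.9]{De}. Hence $|I|\le C(|\zeta|+|\lambda|)^K$ for some $K$. The second part is therefore at most
\[
C|\zeta|^{K'}e^{-r\Re u}e^{-\eps r\rho_j\cos\theta/2}
\]
for some $K'$. Since $|\zeta|$ is a power of $\rho_j$, this is negligible compared with $(r\rho_j)^{-N/2}e^{-r\Re u}$. The claim follows.

Formula \eqref{eq:uniform} defines stability conditions on the blocks. The exponent in it equals $-ru-\frac N2\log(r\rho_j)+O(1)$. Given $\eta>0$, it is within $R_j=\eta r\rho_j$ of $w_j$ for all $r\ge1$, once the region is small enough. By \eqref{eq:separation}, Proposition \ref{prop:glue} applies for small $\eta$. It gives a lift whose slicings are within $1/8$ of the glued slicings. By \eqref{eq:uniform}, these are within $1/8$ of the thimble slicings. So the lift is canonical.
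\end{proof}

\begin{prop}\label{prop:local}
If $F_0$ is prepared, then there is a canonical lift over $U\times[1,\infty)$ for some neighbourhood $U$ of $F_0$.
\end{prop}

\begin{proof}
We first show that the $F\in V$ with a critical point not of type $A_1$ or $A_2$ form a set of codimension at least $2$. At such a point $x$ there is a tangent direction $e$ with
\[
dF(x)=0,\qquad D^2F(x)(e,\cdot)=0,\qquad D^3F(x)(e,e,e)=0.
\]
The pairs $(x,[e])$ form an irreducible variety of dimension $2N-1$. By (a), the first two equations impose $2N$ independent linear conditions, already on quadratic polynomials. The third vanishes on quadratic polynomials. It is therefore independent of the others unless it vanishes on all of $V$. This happens only on a proper closed set of pairs, because $V$ contains monomials with negative exponents. Counting dimensions gives the assertion.

Let $U$ be a ball and $R$ a number as in Proposition \ref{prop:boundary}, and let $\mathbb D=\{|\zeta|\le R\}$. For general $F\in U$, all functions $F+\zeta x^v$ have only critical points of type $A_1$ or $A_2$. By Proposition \ref{prop:mild} and compactness, for such $F$ the family $r(F+\zeta x^v)$ has a canonical lift for $\zeta\in\mathbb D$ and $r\ge r_0(F)$. Over $\partial\mathbb D$ it agrees with the lift of Proposition \ref{prop:boundary}.

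Fix one general $F_1$. Apply Proposition \ref{prop:hartogs} to the convex set $U\times[1,\infty)$ with the base point $(F_1,r_0(F_1))$. We obtain a lift of $Z_{r(F+\zeta x^v)}$ over $U\times[1,\infty)\times\mathbb D$. For every general $F$ and large $r$ it agrees with the canonical lift on $\partial\mathbb D$, and hence on $\mathbb D$. Its restriction to $\zeta=0$ is canonical by $(*)$.
\end{proof}

\subsection{Descent and existence}

The following argument is a version of the induction of stability conditions in \cite{MMS}.

\begin{lem}\label{lem:descent}
Proposition \ref{prop:local} holds for every $F_0\in\tB$.
\end{lem}

\begin{proof}
Let $p(x)=x^k$ be the covering of Lemma \ref{lem:cover}, with group $\Gamma$. Proposition \ref{prop:local} gives a canonical lift $\sigma'=(Z',\cP')$ for the functions $rF\circ p$, where $F$ lies in a ball $U$ around $F_0$ and $r\ge1$. The group $\Gamma$ preserves the central charges and the thimble slicings. By uniqueness it preserves $\sigma'$. For $Z=Z_{rF}$ we have $Z'\circ p^*=Z$ and $Z\circ p_*=k^NZ'$.

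Call $\sigma=(Z,\cP)$ \emph{compatible} with $\sigma'$ if $p^*$ and $p_*$ preserve semistable objects and their phases. We claim that $\sigma$ is compatible as soon as both functors move phases by at most $1/10$. Let $0\neq E'\in\cP'(\psi)$, and let $A\to p_*E'\to A'$ be the triangle in which $A$ is the first HN factor. Then
\[
0\to p^*A\to\bigoplus_\gamma\gamma E'\to p^*A'\to0
\]
is exact in $\cP'(\psi-\frac12,\psi+\frac12]$, and its middle term is semistable of phase $\psi$. Hence $Z(A)=Z'(p^*A)$ has phase at most $\psi$. Since $Z(p_*E')$ has phase $\psi$, we get $p_*E'\in\cP(\psi)$. The assertion for $p^*$ follows from the two adjunctions.

Let $F$ be Morse. By (T4) both functors preserve the coaisles of the thimble slicings, and by adjunction they preserve the aisles. By the claim and Proposition \ref{prop:mild}, the canonical lift at $rF$ is compatible with $\sigma'$ for large $r$.

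Starting from such a point, lift a smooth path in $U\times[1,\infty)$ as far as possible. The claim shows that compatibility is open and closed along the path. Since $p_*p^*=k^N$ on $K_0(\cD)$, compatibility gives $\|W\|_\sigma\le k^{-N}\|W\circ p_*\|_{\sigma'}$. By Lemma \ref{lem:path} the whole path lifts. So a compatible $\sigma$ exists at every point of $U\times[1,\infty)$. It satisfies $\phi^\pm_\sigma(E)=\phi^\pm_{\sigma'}(p^*E)$. Hence it is unique and continuous, and by the previous paragraph it is canonical.
\end{proof}

We can now prove our first theorem.

\begin{thm}\label{thm:laurent}
Let $\Delta\subset\R^N$ be a lattice polytope with $0$ in its interior, let $B$ be the space of nondegenerate Laurent polynomials with Newton polytope $\Delta$, and let $\cD$ be their Fukaya--Seidel category. There is a unique holomorphic map $\sigma\colon\tB\to\Stab(\cD)$ such that
\begin{itemize}
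\item[(i)] the central charge of $\sigma(F)$ is $L\mapsto\int_Le^{-F}\Omega$;
\item[(ii)] $d(\cP_{\sigma(rF)},\cQ_{rF,\theta})\to0$ as $r\to\infty$, for every Morse $F$ and admissible $\theta$.
\end{itemize}
This map is equivariant for deck transformations. If $F$ has $n$ critical values with distinct imaginary parts, then for large $r$ the stable objects of $\sigma(rF)$ are exactly the shifts of the horizontal thimbles.
\end{thm}

\begin{proof}
The lifts of Lemma \ref{lem:descent} patch to a canonical lift over $\tB\times[1,\infty)$. By uniqueness, its value at $(F,r)$ depends only on $rF$. This defines $\sigma$, which is holomorphic because $Z_F$ is. Property (ii) is contained in Proposition \ref{prop:mild}. Uniqueness of canonical lifts gives uniqueness, and hence equivariance.

In the last situation the horizontal thimbles $L_1,\dots,L_n$ are the thimbles for small $\theta$, and $\phi_{rF}(L_j)-\phi_{rF}(L_i)\to+\infty$ for $i<j$. Shift them into a common interval of phases of length $1$. For large $r$ there are then no morphisms of degree at most $1$ between different ones. They generate a semisimple heart \cite{Ma}, and the stability condition which $Z_{rF}$ defines on it is the canonical one.
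\end{proof}

\section{Relations with quantum cohomology}

Let $X$ be a smooth toric Fano variety. By Theorems \ref{thm:mirror} and \ref{thm:laurent}, $\sigma(F_t)$ is a stability condition on $D^b(\coh X)$ with central charge $Z_\tau$. The fibres of $t\mapsto\tau$ are connected, so it depends only on $\tau$. We denote it by $\sigma_\tau$. In this section we determine its behaviour in the two limits.

\subsection{A Schwarz lemma}

Fix a Euclidean norm on $H^2(X,\R)$, and use its Hermitian extension and its dual. Fix a homogeneous basis $1,a_1,\dots,a_{n-1}$ of $H^*(X)$, and put $d_j=\deg a_j\ge1$. The next proof is modelled on Ahlfors's proof of the Schwarz lemma.

\begin{prop}\label{prop:schwarz}
There is a constant $A_0$, depending only on $X$, with the following property. Suppose that $|e^{\tau\cdot\beta}|R^{c_1\cdot\beta}\le1$ for $|\tau-\tau_0|\le R$ and all classes $\beta$ occurring in \eqref{eq:product}. Then
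\[
\|Z_{\tau_0}^{a_j}\|_{\sigma_{\tau_0}}\le(A_0/R)^{d_j}\qquad(1\le j<n).
\]
\end{prop}

\begin{proof}
Write $\tau=\tau_0+Rs$ and $b=1-|s|^2$, where $|s|\le1$. For $A\ge1$ and a $\sigma_\tau$-semistable object $E$, define a linear form $y$ on $H^*(X)$ and a number $g$ by
\[
y(a)=\Big(\frac{Rb}A\Big)^{\deg a}\frac{Z^a_\tau(E)}{Z_\tau(E)}\quad(a\text{ homogeneous}),\qquad g(s,E)=\sum_{j}|y(a_j)|^2.
\]
The support property is uniform on the closed ball. So $\sup g$ is finite, depends continuously on $A$, and tends to $0$ as $A\to\infty$. If $\sup g\le1$ for $A=1$, the estimate holds. Otherwise choose $A$ with $\sup g=1$. It suffices to bound $A$.

For $\eta>0$, the function $g\,|Z_\tau(E)|^{-\eta}$ attains its maximum. Indeed, the masses in a maximizing sequence $(s_k,E_k)$ are bounded. So we may assume that $s_k$ converges and that the class of $E_k$ is constant. At the limit point, the HN factors of the $E_k$ have finitely many classes, and $\phi^+(E_k)-\phi^-(E_k)\to0$. Hence $E_k$ is semistable there for large $k$.

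Let $(s,E)$ be a maximum point. Then $|s|<1$. If $E$ were not stable, its form $y$ would be a convex combination of the forms of its stable factors. One of them would have smaller mass and no smaller $g$, which is impossible. So $E$ is stable, and it stays stable near $s$. Since $|Z_\tau(E)|$ has a uniform positive lower bound, $g(s,E)\to1$ as $\eta\to0$.

The function $\log|Z_\tau(E)|$ is pluriharmonic, and its gradient is bounded independently of $\eta$. At the maximum point we therefore have $|\partial g|=O(\eta)$ and $\square\log g\le0$, where $\square=\sum_k\partial_k\bar\partial_k$ in orthonormal coordinates $s_k$. Thus $\square g\le o(1)$ as $\eta\to0$.

Write $y(a_j)=b^{d_j}f_j$, where $f_j$ is holomorphic in $s$. The Cauchy--Schwarz inequality gives
\[
\square\big(b^{2d_j}|f_j|^2\big)\ge\tfrac12b^{2d_j}|\partial f_j|^2-Cb^{2d_j-2}|f_j|^2 .
\]
Sum over $j$ and multiply by $b^2$. For small $\eta$ we get $b^{d_j+1}|\partial f_j|\le C$, with $C$ depending only on $X$. Let $e_k\in H^2(X)$ be the coordinate vectors. By \eqref{eq:product} and \eqref{eq:qde},
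\[
A^{-1}b^{d_j+1}\partial_kf_j=y(e_k)y(a_j)-y(e_k\cup a_j)-\sum_\beta e^{\tau\cdot\beta}\Big(\frac{Rb}A\Big)^{c_1\cdot\beta}y\big((e_k*a_j)_\beta\big).
\]
The last sum is $O(1/A)$ by hypothesis. Letting $\eta\to0$, we find a linear form $y$ with
\[
y(1)=1,\qquad\sum_j|y(a_j)|^2=1,\qquad\max_{j,k}|y(e_k)y(a_j)-y(e_k\cup a_j)|\le C/A.
\]
The first two conditions define a sphere. The maximum in the third does not vanish on it. For a zero would be a ring homomorphism $H^*(X)\to\C$, since $H^2(X)$ generates, and a ring homomorphism kills all classes of positive degree. By compactness the maximum has a positive lower bound, and $A$ is bounded.
\end{proof}

Define the \emph{depth} of $\tau$ as the infimum of $-\Re(\tau\cdot\beta)/|\beta|$ over nonzero effective classes $\beta$. The large radius limit is $\depth(\tau)\to\infty$. For large depth we may take $R=\depth(\tau)/2$. Together with Lemma \ref{lem:path} and \eqref{eq:qde}, this gives
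\begin{equation}\label{eq:deep}
\|Z_\tau^{a_j}\|_{\sigma_\tau}\le\frac C{\depth(\tau)},\qquad\dist(\sigma_\tau,\sigma_{\tau+2\pi i\xi})\le\frac{C|\xi|}{\depth(\tau)}\quad(\xi\in H^2(X,\R)).
\end{equation}
Write $\sigma_{\tau,r}=\sigma_{\tau+(\log r)c_1}=\sigma(rF_t)$. For $r\ge1$ and $\tau$ in a fixed ball, the proposition applies at $\tau+(\log r)c_1$ with $R$ a small constant multiple of $1/r$. Hence, for $\tau,\tau'$ in this ball,
\begin{equation}\label{eq:lipschitz}
\dist(\sigma_{\tau,r},\sigma_{\tau',r})\le Cr|\tau-\tau'|.
\end{equation}

\subsection{The large radius limit}

\begin{lem}\label{lem:pic}
For every line bundle $L$ we have $\sigma_{\tau+2\pi ic_1(L)}=\sigma_\tau\otimes L$.
\end{lem}

\begin{proof}
The translation is induced by a loop in $B$. By Theorem \ref{thm:laurent} there is an autoequivalence $\Psi$ with $\sigma_{\tau+2\pi ic_1(L)}=\Psi\sigma_\tau$ for all $\tau$. The definition of $Z_\tau$ gives $Z_{\tau+2\pi ic_1(L)}(E\otimes L)=Z_\tau(E)$. The $Z_\tau$ span $\Hom(K_0(X),\C)$, by \eqref{eq:qde} and because $H^2(X)$ generates quantum cohomology at large depth. So $\Psi$ acts on $K_0(X)$ as $\otimes L$.

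By Bondal--Orlov \cite{BO}, autoequivalences of a Fano variety are composed of shifts, automorphisms and twists by line bundles. Thus $\Psi=(\otimes L)\circ f_*[k]$, where $f$ acts trivially on $K_0(X)$ and on the Picard group. Such an $f$ lifts to a graded automorphism of the Cox ring, and so it lies in the identity component of $\mathrm{Aut}(X)$, see \cite{Cox}. It therefore fixes every exceptional object, these being rigid. Hence it fixes the thimble slicings, and by uniqueness it fixes every $\sigma_\tau$. Finally, the values of $\phi^+(\co_x)$ for $\sigma_\tau$ and $\Psi\sigma_\tau$ differ by $|k|$. So $k=0$ by \eqref{eq:deep}.
\end{proof}

The first half of the next proof uses a comparison between $\sigma\otimes H$ and $\sigma[1]$ of the kind exploited by Li \cite{Li1,Li2}.

\begin{prop}\label{prop:geometric}
If $\depth(\tau)$ is large enough, then all skyscraper sheaves $\co_x$ are $\sigma_\tau$-stable of the same phase.
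\end{prop}

\begin{proof}
Let $H$ be very ample. By \eqref{eq:deep} and Lemma \ref{lem:pic}, we may assume that the slicings of $\sigma_\tau$ and $\sigma_\tau\otimes H$ have distance at most $1$. Let $A\to\co_x$ be the first HN factor, of phase $\phi$. Then $\phi^-(A\otimes H^{-j}[j])\ge\phi$ for all $j\ge0$.

Choose $N$ sections of $H$ whose common zero scheme $Y$ is finite and contains $x$ as a reduced point. The Koszul resolution shows that $\phi^-(A\otimes^{\mathbf L}\co_Y)\ge\phi$. The summand $A\otimes^{\mathbf L}\co_x$ is a sum of shifts of $\co_x$. It contains $\co_x$ itself, because $\Hom(A,\co_x)\ne0$. Hence $\phi^-(\co_x)\ge\phi$, and $\co_x$ is semistable.

Let $E$ be a stable factor of $\co_x$. As the depth tends to infinity, $S(\tau)\to1$ and $|Z_\tau(E)|\le|Z_\tau(\co_x)|\to1$. By \eqref{eq:deep}, all $Z_\tau^{a_j}(E)$ tend to $0$, uniformly in $x$ and $E$. So the components of $e^{-\tau}\widehat\Gamma_X\Ch(E)$ of degree less than $N$ tend to $0$. The lowest nonzero component of this class is that of $\Ch(E)$, which lies in a fixed lattice. For large depth it must have degree $N$. Thus $[E]=k[\co_x]$ with $k=\chi(E)\in\Z$, and $k>0$ since $E$ and $\co_x$ have the same phase. These integers add up to $1$ over the stable factors. So $\co_x$ is stable.

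For a numerical stability condition on a connected smooth projective variety, stability of all skyscraper sheaves implies that their phases agree \cite[Prop.~2.9]{FLZ}.
\end{proof}

\subsection{Paths to semiorthogonal decompositions}

Combining the preceding results, we obtain our second theorem.

\begin{thm}\label{thm:toric}
Let $X$ be a smooth toric Fano variety of dimension $N$, and let $n=\dim H^*(X)$. There is a holomorphic map $H^2(X,\C)\to\Stab(D^b(\coh X))$, $\tau\mapsto\sigma_\tau$, with the following properties.
\begin{itemize}
\item[(i)] The central charge of $\sigma_\tau$ is the quantum cohomology central charge $Z_\tau$.
\item[(ii)] $\sigma_{\tau+2\pi ic_1(L)}=\sigma_\tau\otimes L$ for every line bundle $L$.
\item[(iii)] If $\depth(\tau)$ is large enough, all skyscraper sheaves are stable of the same phase. In particular, for every $\tau$ the path $\sigma_{\tau,r}=\sigma_{\tau+(\log r)c_1}$ is geometric for small $r>0$.
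\item[(iv)] Fix any $\tau$, and let $h_1>\dots>h_l$ be the imaginary parts of the eigenvalues of $c_1*_\tau$. The subcategories
\[
\cA_j=\{0\}\cup\Big\{E\ \Big|\ \lim_{r\to\infty}\frac{\pi\phi^\pm_{\sigma_{\tau,r}}(E)}r=-h_j\Big\}
\]
form a semiorthogonal decomposition of $D^b(\coh X)$. Each $\cA_j$ is generated by an exceptional sequence, whose length is the number of eigenvalues with imaginary part $h_j$, counted with multiplicity.
\item[(v)] For $\tau$ in a dense open set we have $l=n$. In this case there is a full exceptional sequence $(E_1,\dots,E_n)$ whose shifts are exactly the $\sigma_{\tau,r}$-stable objects for all large $r$. The central charge of $E_j$ is asymptotic to a nonzero multiple of $r^{-N/2}e^{-ru_j}$, where $u_j$ is the eigenvalue with imaginary part $h_j$.
\end{itemize}
\end{thm}

\begin{proof}
Statements (i)--(iii) have been proved. For the last part of (iii), note that $\depth(\tau+(\log r)c_1)\to\infty$ as $r\to0$, since $c_1$ is ample.

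By Sard's theorem, $F_t$ is Morse for general $t$. The derivative of a critical value with respect to $t_i$ is the value of $e^{t_i}x^{b_i}$ at the critical point. These values determine the point, so the difference of two critical values is a nonconstant holomorphic function of $t$. Hence $l=n$ on a dense open set. The rest of (v) follows from Theorem \ref{thm:laurent} and stationary phase.

For (iv), take $\tau'$ close to $\tau$ as in (v), with exceptional sequence $(E_i)$ and eigenvalues $u_i'$. Let $\cA_j'$ be generated by the $E_i$ with $\Im u_i'$ close to $h_j$. These subcategories form a semiorthogonal decomposition with the required ranks. For a fixed $E\neq0$ and large $r$, the filtration of $E$ by shifts of the $E_i$ is its HN filtration for $\sigma_{\tau',r}$. So $\pi\phi^\pm_{\sigma_{\tau',r}}(E)/r$ tends to $-\Im u_i'$, where $i$ is the last, respectively the first, index occurring in $E$.

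Fix $\eps>0$ smaller than a third of every gap between the $h_j$. If $\tau'$ is close enough to $\tau$, then \eqref{eq:lipschitz} shows that a nonzero object $E$ lies in $\cA_j'$ if and only if
\[
\limsup_{r\to\infty}\big|\pi\phi^\pm_{\sigma_{\tau,r}}(E)/r+h_j\big|\le\eps
\]
for both signs. Hence $\cA_j'$ does not depend on $\tau'$, once $\tau'$ is close to $\tau$. As $\eps$ may be arbitrarily small, $\cA_j'=\cA_j$.
\end{proof}

\end{document}
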